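\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gset}{\mathcal{U}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rob}{\operatorname{rob}}
\newcommand{\rej}{\operatorname{rej}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Sublinear Prophet Inequalities for Intersections of Linear Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A gambler inspects elements with independent random weights, one at a time, and must keep the set of accepted elements independent in each of $p$ matroids. Kleinberg and Weinberg proved that a prophet who sees all the weights in advance earns at most $4p-2$ times as much as the gambler. The best upper bound known is $p+1$, and the best lower bound is $\Omega(p/\log p)$. We prove that the ratio is $O(p\log\log p/\log p)$ whenever the matroids are representable over a common field. This covers partition matroids, from which the known lower bounds are built, as well as laminar, transversal and graphic matroids. For representable matroids the ratio is therefore not linear in $p$, and it is now determined up to a factor of $O(\log\log p)$.

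When distinct positive weights differ by a factor of at least $\log p$, we obtain $O(p/\log p)$, which is tight for that class of instances. In particular, this upper bound holds for Bernoulli weights. Both results extend to matchings in hypergraphs whose edges have at most $p$ vertices.
\end{abstract}

\section{Introduction}

The prophet inequality of Krengel, Sucheston and Garling~\cite{KS} says that a gambler who stops a sequence of independent non-negative random variables can secure, in expectation, half of its largest term. In 2012, Kleinberg and Weinberg~\cite{KW} let the gambler accept any set $A$ from a family $\mathcal I$ of feasible sets, and gave online algorithms satisfying
\begin{equation}\label{eq:prophet}
\alpha\cdot\E[w(A)]\;\ge\;\E\Big[\max_{B\in\mathcal I}w(B)\Big]
\end{equation}
with $\alpha=2$ when $\mathcal I$ is a matroid and $\alpha=4p-2$ when it is an intersection of $p$ matroids. The first factor is optimal. The second has since been lowered to $p+1$~\cite{MNV}, but its order of growth has remained open, even for partition matroids~\cite{CCFPW,SVW}. The strongest lower bound, due to Fotakis, Platanos and Tolias~\cite{FPT}, is $\Omega(p/\log p)$.

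In this paper we show that~\eqref{eq:prophet} holds with
\[
\alpha=O\!\left(\frac{p\log\log p}{\log p}\right)
\]
for every intersection of $p$ matroids representable over a common field (Theorem~\ref{thm:general}). To our knowledge this is the first $o(p)$ bound, even for partition matroids with Bernoulli weights. If distinct positive weights differ by a factor of at least $\log p$, the bound improves to $O(p/\log p)$ (Theorem~\ref{thm:separated}), and the construction of~\cite{FPT} shows that this is tight. The algorithm does not need to know the arrival order, and the order may adapt to the weights already revealed. Its decisions are made by thresholds, so it can be read as a posted-price mechanism, for instance for single-minded buyers who each want at most $p$ items.

The algorithm fixes the distribution of a random feasible set $A$ and chooses its thresholds so that the accepted set has exactly that distribution. This is profitable as long as membership in $A$ is hard to predict. If the history makes an element very likely to belong to $A$, then the algorithm has to accept it even when its weight is low. Our first candidate for $A$ is a random sample, at rate $c\approx(\log p)/p$, of the solution of an imaginary prophet.

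What the sample reveals depends on the \emph{slack} of its elements. This is the logarithm of the ratio between the probability that an element has a given weight and the probability that the prophet takes it at that weight. If slacks are $O(p)$, the sample reveals only a small multiple of $\log p$ nats per element of the prophet's solution. Since the weights are independent, this inflates a typical conditional probability by at most $\sqrt p$, and the factor $c$ absorbs the increase. If slacks are much larger than $p$, we use many smaller samples instead. They must be jointly feasible, and a rank argument shows that this can be arranged while each reveals little about the others, compared with its slack. Finally, different weight classes are drawn from independent prophets, and conflicts between them are settled in favor of the heavier class.

The statement one would most like is that the optimal $\alpha$ is $\Theta(p/\log p)$ for all matroids and all distributions. We fall short of it in two ways. A factor of $\log\log p$ remains for arbitrary distributions, and for non-representable matroids we do not improve on $p+1$. Section~\ref{sec:lb} locates both obstacles. We also make no claim of computational efficiency, and our constants are large.

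\subsection{Related work}

Feldman, Svensson and Zenklusen~\cite{FSZ} improved $4p-2$ to $e(p+1)$ for large $p$. Correa et al.~\cite{CCFPW} obtained $p+1$ for unit-capacity partition matroids, and MacRury, Nuti and Vondr\'ak~\cite{MNV} obtained it for all $p$-matchoids, building on~\cite{KP}. The guarantees of~\cite{FSZ,MNV} hold against a linear relaxation whose integrality gap can be $p-1$~\cite{CL}, so no guarantee of that kind can be sublinear.

The preprint~\cite{KW} asserts that linear growth is necessary, using an example made of partition matroids. That example needs more matroids than stated, and the later literature credits it with $\Omega(\sqrt p)$. Theorem~\ref{thm:general} shows that no example made of partition matroids can give a linear bound. Saxena, Velusamy and Weinberg~\cite{SVW} improved the lower bound to $p^{1/2+\Omega(1/\log\log p)}$. Besides the $\Omega(p/\log p)$ bound, which builds on~\cite{RS}, the paper~\cite{FPT} proves a lower bound of $p\,e^{-O(\sqrt{\log p})}$ for i.i.d.\ Bernoulli weights.

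Several of our tools come from earlier work. Selecting online by simulating a random feasible set, and choosing that set by maximum entropy, are central to the stationary contention resolution schemes of Aminian, Niazadeh and Nuti~\cite{ANN}. Kesselheim et al.~\cite{KMPS} design online algorithms that track the posterior of the offline optimum. The trade-off between the information in a selection and the remaining value underlies the bounds of Rubinstein~\cite{Rub} and Zhang~\cite{Zhang} for downward-closed constraints, which depend on the number of elements. Lemma~\ref{lem:threads} is in the spirit of correlation rounding~\cite{RT}. The chain in Lemma~\ref{lem:flag} is a principal partition, or Harder--Narasimhan filtration; principal partitions were applied to prophet inequalities in~\cite{KP,MNV}. Lemma~\ref{lem:recouple} is an entropy version of the two-families theorem of Bollob\'as~\cite{Bol}, and uses the determinant method of Lov\'asz~\cite{Lov} and Alon~\cite{Alon}.

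\section{Preliminaries}

\paragraph{Bayesian online selection.}
The elements $x$ of a finite set $\gset$ have independent non-negative weights $w(x)$ with known distributions. We write $\opt$ for the expected maximum weight of a feasible set, and assume that it is finite. An online algorithm sees the weight of each element on arrival and must accept or reject it at once. It is \emph{monotone} if raising the current weight never lowers the probability of acceptance. Our \emph{adversary} is the online weight-adaptive adversary of~\cite{KW}. It picks each next element, possibly at random, knowing the weights revealed so far and no others.

\paragraph{Linear matchoids.}
Fix a field and finitely many finite-dimensional vector spaces $V_j$ over it. In a \emph{linear $p$-matchoid}, every element is assigned a vector in at least one and at most $p$ of these spaces. A set is feasible if, for each $j$, the vectors of its members in $V_j$ are linearly independent, counted with multiplicity. An intersection of $p$ matroids representable over the field is the case of exactly $p$ spaces. Hypergraph matching is the case of one line $V_j$ for each vertex. Partition, laminar, transversal and graphic matroids are all representable over $\mathbb Q$.

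Extending the field does not affect feasibility, so we assume that it is infinite. Since $p$ is only an upper bound, we also assume $p\ge e^8$. All logarithms are natural unless a base is shown. We write $\spn{A}_j$ for the span of the vectors of $A$ in $V_j$, and $|A|_j$ for their number. Thus $\sum_j|A|_j\le p|A|$. The \emph{$\phi$-sample} of a set keeps each member independently with probability $\phi$.

\paragraph{Information.}
We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. Besides the chain rule and the data processing inequality, we use the following standard facts~\cite{CT}.
\begin{itemize}
\item[(F1)] If $Z$ is a function of $Z'$, then $\min\{t,\Pr[\mathcal E\mid Z]\}\ge\E\big[\min\{t,\Pr[\mathcal E\mid Z']\}\mid Z\big]$ for every event $\mathcal E$ and constant $t$. This is Jensen's inequality.
\item[(F2)] For any distributions $\nu_Y$ depending only on $Y$, we have $I(X;Z\mid Y)\le\E\,\KL\big(\mathrm{Law}(X\mid Y,Z)\,\|\,\nu_Y\big)$.
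\item[(F3)] If $X_1,\dots,X_n$ are independent, then $I(X_1,\dots,X_n;Z)\ge\sum_iI(X_i;Z)$.
\item[(F4)] $\KL(\alpha\|\beta)=\sum_ih(\alpha_i,\beta_i)$, where $h(\alpha,\beta)=\alpha\log(\alpha/\beta)-\alpha+\beta$. The function $h$ is non-negative and is at least $\alpha(\log(\alpha/\beta)-1)$.
\end{itemize}

\section{Algorithms for Separated Weights}\label{sec:separated}

Throughout this section the positive weights take values in a finite set $w_1>\dots>w_L$ with $w_\ell\ge w_{\ell+1}\log p$. We fix the constants
\[
\varepsilon=10^{-5},\qquad K=200,\qquad c=\frac{\varepsilon\log p}{p}.
\]

\begin{theorem}\label{thm:separated}
For a linear $p$-matchoid with such weights, there is a monotone online algorithm whose expected reward against every adversary is at least $c\cdot\opt/24$.
\end{theorem}

An \emph{atom} is a pair $a=(x,\ell)$ for which $\pi_a=\Pr[w(x)=w_\ell]$ is positive. It has element $x(a)=x$, \emph{class} $\ell$, weight $w_a=w_\ell$, and the same vectors as $x$. Feasibility of a set of atoms is defined through these vectors, so a feasible set contains at most one atom of each element. For a set $A$ of atoms, $A|_U$ is its restriction to the elements in $U$, and $A_{-x}=A|_{\gset-x}$. Let $S$ be the set of realized atoms, let $M\subseteq S$ be a maximum-weight feasible subset, and let $M_\ell$ be the part of $M$ in class $\ell$. Then $\opt=\sum_\ell w_\ell\,\E|M_\ell|$.

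We first show how to imitate a random feasible set online. We then isolate a property that makes the imitation profitable, and construct random sets that have it.

\subsection{Detour: Imitating a random set}

\begin{proposition}\label{prop:imitate}
For every random feasible set $A$ of atoms, there is a monotone online algorithm whose expected reward against every adversary is at least
\[
\val(A)=\sum_aw_a\,\E\big[\min\{\pi_a,\ \Pr[a\in A\mid A_{-x(a)}]\}\big].
\]
\end{proposition}

\begin{proof}
Let $\hat A$ be the set of elements of $A$. Suppose that $x$ arrives after the set $U$ has been seen and $B\subseteq U$ has been accepted. The algorithm computes $\alpha=\Pr[x\in\hat A\mid\hat A\cap U=B]$. It accepts $x$ if $w(x)$ lies in the top $\alpha$ fraction of its distribution, breaking ties at random.

The run can equivalently be generated as follows. Draw $A$ first. When $x$ arrives, draw its quantile uniformly from the top $\alpha$ fraction if $x\in\hat A$, and uniformly from the remainder otherwise. By induction, the law of $A$ given the history is its law given $\hat A\cap U=B$. Hence the quantile of $x$ is uniform given the history, as it should be. The accepted set is $\hat A$, which is feasible.

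For an atom $a$ of $x$, let $\alpha_a$ be the probability of $a\in A$ given the history when $x$ arrives. These numbers sum to $\alpha$. Among events of probability at most $\alpha$, the top quantile collects the most weight, so the conditional expected reward from $x$ is at least $\sum_aw_a\min\{\pi_a,\alpha_a\}$. The history is a function of $A_{-x}$ and of randomness independent of $A$. Now apply (F1) and sum over $x$.
\end{proof}

\subsection{A property guaranteeing a good approximation}

We will assemble $A$ from pieces called threads. Each thread is unpredictable with room to spare, and the spare room pays for what the other threads reveal about it.

\begin{definition}
A random set $T$ of atoms is \emph{$\lambda$-robust} if
\[
\rob_\lambda(T):=\sum_a\E\big[\min\{\pi_a/\lambda,\ \Pr[a\in T\mid T_{-x(a)}]\}\big]\ \ge\ \tfrac34\,\E|T|.
\]
\end{definition}

\begin{definition}
A \emph{thread system} consists of finitely many jointly distributed random sets of atoms, namely \emph{threads} $T_s$, a \emph{discard set} $\Delta$, and subsets $\Delta_s\subseteq\Delta$. It also specifies positive numbers $\lambda_s,\rho_s$ with $\lambda_s\rho_s>e$. We require that:
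\begin{enumerate}
\item each $T_s$ is feasible, is $\lambda_s$-robust, and lies in one fixed class, whose weight we denote by $w(s)$;
\item the threads of any one class are disjoint, and their \emph{shares} $\rho_s$ sum to at most $1$;
\item the set $\bigcup_sT_s\setminus\Delta$ is feasible.
\end{enumerate}
Write $T_{-s}$ for the tuple of all threads other than $T_s$. The \emph{leak} of $T_s$ is
\[
\iota_s=I\big(T_s;(T_{-s},\Delta_s)\big)+\E|\Delta\setminus\Delta_s|.
\]
The \emph{mass} of the system is $W=\sum_sw(s)\,\E|T_s|$. The system is \emph{good} if
\begin{equation}\label{eq:good}
\sum_sw(s)\left(\E|T_s\cap\Delta|+\frac{4\iota_s}{\log(\lambda_s\rho_s)-1}\right)\le\frac W4 .
\end{equation}
\end{definition}

In our applications, $\Delta_s$ is what would be discarded if $T_s$ were absent.

\begin{proposition}\label{prop:good}
If there is a good thread system of mass $W$, then some monotone online algorithm has expected reward at least $W/8$ against every adversary.
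\end{proposition}

\begin{proof}
We make three further independent random choices. Let $\Xi_0$ be a uniformly random set of atoms, and put $\Xi=\Xi_0\setminus\Delta$. Give every element a uniform label in $[0,1]$, and let $U_t$ be the set of elements with label below $t$. Let $u$ be uniform in $[\frac12,1]$, and put $U=U_u$. We apply Proposition~\ref{prop:imitate} to the feasible set
\[
A=\Big(\Xi\cap\bigcup_sT_s\Big)\Big|_U .
\]

Let $O_s=(\Xi,T_{-s})$. We first claim that
\begin{equation}\label{eq:leak}
I(T_s;O_s)\le\iota_s .
\end{equation}
With $Z=(T_{-s},\Delta_s)$, we have $I(T_s;O_s)\le I(T_s;Z)+I(T_s,\Delta;\Xi\mid Z)$. Given $(Z,T_s,\Delta)$, the set $\Xi$ is uniform among the sets avoiding $\Delta$. Its relative entropy with respect to a uniform set avoiding $\Delta_s$ is $|\Delta\setminus\Delta_s|\log2$. So (F2) gives~\eqref{eq:leak}.

For an atom $a$ of the element $x$, define
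\[
\beta_{s,a}=\Pr\big[a\in T_s\mid u,\,U-x,\,T_s|_{U-x}\big],\qquad
\alpha_{s,a}=\Pr\big[a\in T_s\mid u,\,U-x,\,T_s|_{U-x},\,O_s\big].
\]
The tuple $Y=(u,U,\Xi,(T_s|_{U-x})_s)$ determines $A_{-x}$. Because the threads are disjoint,
\[
\Pr[a\in A\mid Y]=\one[x\in U]\,\one[a\in\Xi]\sum_s\Pr[a\in T_s\mid Y].
\]
Apply (F1) to condition on $Y$, divide $\pi_a$ among the threads of its class according to their shares, and apply (F1) to each term. Given $u$, the event $x\in U$ has probability at least $\frac12$ and is independent of the other variables involved. Therefore
\begin{equation}\label{eq:val}
\val(A)\ge\frac12\sum_sw(s)\sum_a\E\big[\one[a\in\Xi]\min\{\rho_s\pi_a,\alpha_{s,a}\}\big].
\end{equation}

Fix $s$ and omit it from the notation. Let $\kappa_a=\min\{1,\pi_a/(\lambda\beta_a)\}$, with $\kappa_a=1$ if $\beta_a=0$. If $\alpha_a\le\lambda\rho\beta_a$, then $\kappa_a\alpha_a\le\rho\pi_a$. Hence in all cases
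\begin{equation}\label{eq:split}
\min\{\rho\pi_a,\alpha_a\}\ge\kappa_a\alpha_a-\alpha_a\one[\alpha_a>\lambda\rho\beta_a].
\end{equation}
For the first term on the right, the definition of $\alpha_a$ and the independence of $\Xi_0$ give
\[
\E\big[\one[a\in\Xi]\kappa_a\alpha_a\big]=\tfrac12\,\E\big[\kappa_a\one[a\in T\setminus\Delta]\big]
\ge\tfrac12\big(\E[\min\{\beta_a,\pi_a/\lambda\}]-\Pr[a\in T\cap\Delta]\big).
\]
By (F1), the sum of this over $a$ is at least $\frac12(\rob_\lambda(T)-\E|T\cap\Delta|)$.

For the second term, reveal $T$ one element at a time in order of labels. The chain rule gives
\[
I(T;O)=\int_0^1\sum_xI\big(T|_x;O\mid U_t-x,\ T|_{U_t-x}\big)\,dt .
\]
The average of the integrand over $t\in[\frac12,1]$ is thus at most $2\iota$, by~\eqref{eq:leak}. By (F4), this average is at least
\[
\sum_a\E\,h(\alpha_a,\beta_a)\ge(\log(\lambda\rho)-1)\sum_a\E\big[\alpha_a\one[\alpha_a>\lambda\rho\beta_a]\big].
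\]
Substituting both estimates into~\eqref{eq:val}, we obtain
\[
\val(A)\ge\frac14\sum_sw(s)\left(\rob_{\lambda_s}(T_s)-\E|T_s\cap\Delta|-\frac{4\iota_s}{\log(\lambda_s\rho_s)-1}\right)
\ge\frac14\Big(\frac{3W}4-\frac W4\Big). \qedhere
\]
\end{proof}

\subsection{Obtaining robust threads}

The next lemma sorts most of the prophet's solution by slack. It is the only place where we use that $M$ is chosen from independently realized atoms. Put $\lambda_0=p^{1/4}$, and $\lambda_k=\exp(K2^kp)$ for $k\ge1$.

\begin{lemma}\label{lem:threads}
For each class $\ell$ there are finitely many disjoint random subsets $M_\ell^0,M_\ell^1,\dots$ of $M_\ell$ such that $\sum_k\E|M_\ell^k|\ge\frac23\E|M_\ell|$, and the $(c4^{-k})$-sample of $M_\ell^k$ is $\lambda_k$-robust for every $k$.
\end{lemma}

\begin{proof}
In this proof all atoms belong to class $\ell$. We write $M$ for $M_\ell$ and $m$ for $\E|M|$. Put
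\[
\tau_0=\sqrt p,\qquad\tau_k=1/\lambda_k\quad(k\ge1),\qquad\gamma_k=12K2^{-k}cp\quad(k\ge0).
\]
A \emph{record} is a random variable $Y$ with finitely many values, generated from $M$ using independent randomness, together with a set $P\subseteq M$ determined by $Y$. Writing $y_a=\Pr[a\in M\mid Y]$, define
\[
\Phi(Y)=I(Y;M)+\E\sum_{a\in P}(p+\log\pi_a)+\sum_{k\ge0}\gamma_k\sum_a\E[\min\{y_a,\tau_k\pi_a\}].
\]
This potential has a minimizer. Indeed, a record amounts to a finite mixture of pairs $(\nu,P)$, where $\nu$ is a law supported on sets containing $P$ and the laws $\nu$ average to the law of $M$. The potential is the average of a continuous function of $(\nu,P)$, and the convex hull of a compact set in finite dimension is compact.

Fix a minimizer $Y$. Comparison with the trivial record gives
\begin{equation}\label{eq:phi}
\Phi(Y)\le m\sum_k\gamma_k=24K\varepsilon\,m\log p .
\end{equation}
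Define
\[
Q_k=\{a\notin P:\ \tau_{k+1}\pi_a<y_a\le\tau_k\pi_a\},\qquad M^k=M\cap Q_k,\qquad q_k=\E|M^k|.
\]
Only finitely many of the sets $Q_k$ are ever nonempty.

\emph{These sets cover most of $M$.} Let $s_a=\Pr[a\in S\mid Y]$, so that $s_a\ge y_a$. The weights are independent, so data processing, (F3) and (F4) give
\[
I(Y;M)\ge I(Y;S)\ge\sum_a\E\,h(s_a,\pi_a).
\]
If $a\in P$, then $s_a=y_a=1$ and $h(1,\pi_a)+p+\log\pi_a\ge p-1\ge\frac14\log p$. If $a\notin P$ and $y_a>\sqrt p\,\pi_a$, then $h(s_a,\pi_a)\ge y_a(\frac12\log p-1)\ge\frac14y_a\log p$. Every other atom with $y_a>0$ lies in some $Q_k$. Hence $\Phi(Y)\ge\frac14(m-\sum_kq_k)\log p$, and~\eqref{eq:phi} yields $m-\sum_kq_k\le96K\varepsilon m\le m/3$.

\emph{Their samples are robust.} Fix $k$, let $\phi=c4^{-k}$, and let $T$ be the $\phi$-sample of $M^k$. Consider the record $Y'=(Y,T)$ with $P'=P\cup T$, and write $y'_a=\Pr[a\in M\mid Y']$. We bound $I(T;M\mid Y)$ by (F2), using a reference set that contains each $a\in Q_k$ independently with probability $\phi y_a$. An atom of $Q_k$ contributes at most $\phi\log(1/y_a)$ to the relative entropy if it is in $M$. Otherwise it contributes $-\log(1-\phi y_a)\le2\phi y_a$. So the first two terms of $\Phi$ together increase by at most
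\[
\E\sum_{a\in Q_k}\phi y_a\Big(\log\frac{\pi_a}{y_a}+2+p\Big)\le\phi q_k\,(K2^{k+1}p+2+p)\le3K2^kp\,\phi q_k=\frac{\gamma_kq_k}4 .
\]
By (F1), no summand of the third term increases in conditional expectation given $Y$. The summands with index $k$ and $a\in Q_k$ decrease by a total of $\gamma_k(q_k-q'_k)$, where
\[
q'_k=\E\sum_{a\in Q_k}\min\{y'_a,\tau_k\pi_a\}.
\]
Since $Y$ is a minimizer, $q'_k\ge\frac34q_k$.

For $a\in Q_k$ we have $\Pr[a\in T\mid Y,T_{-x(a)}]=\phi\Pr[a\in M\mid Y,T_{-x(a)}]$. Also $\phi\tau_k\le1/\lambda_k$ for every $k$. Two applications of (F1) now give
\[
\rob_{\lambda_k}(T)\ge\phi\,\E\sum_{a\in Q_k}\min\big\{\tau_k\pi_a,\ \Pr[a\in M\mid Y,T_{-x(a)}]\big\}\ge\phi q'_k\ge\tfrac34\E|T|. \qedhere
\]
\end{proof}

We call $M^0_\ell$ the \emph{low-slack} part of $M_\ell$, and $M_\ell^+=\bigcup_{k\ge1}M_\ell^k$ its \emph{high-slack} part. The two parts need different thread systems.

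\subsection{Tools from linear algebra}

Fix an order on the atoms in which heavier classes come first. For a feasible set $N$ and a subspace $X\subseteq V_j$, let $\rej_j(N,X)$ consist of the atoms of $N$ whose vector in $V_j$ lies in the span of $X$ and the earlier atoms of $N$. This set grows with $X$, the remaining vectors of $N$ are independent modulo $X$, and
\begin{equation}\label{eq:rej}
|\rej_j(N,X)|=\dim(\spn N_j\cap X)\le\dim X .
\end{equation}
In particular, if $B$ is the $c$-sample of $N$, then
\begin{equation}\label{eq:sample}
\E\dim(\spn B_j\cap X)\le\E|B\cap\rej_j(N,X)|\le c\dim X .
\end{equation}

The next lemma controls intersections with a random subspace by means of a fixed chain.

\begin{lemma}\label{lem:flag}
Let $\psi(X)=\sum_i\omega_i\dim(X\cap Z_i)$ for finitely many subspaces $Z_i$ of a finite-dimensional space $V$ and numbers $\omega_i\ge0$. There are subspaces $F_\theta$, for $0\le\theta\le\infty$, that decrease with $\theta$, form a right-continuous step function, vanish for large $\theta$, and satisfy
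\begin{equation}\label{eq:flag1}
\int_0^\infty\dim F_\theta\,d\theta=\psi(V).
\end{equation}
Moreover, for every $\eta\in[0,\infty]$ and every subspace $X\supseteq F_\eta$,
\begin{equation}\label{eq:flag2}
\psi(X)-\psi(F_\eta)\le\int_0^\eta\big(\dim(X\cap F_\theta)-\dim F_\eta\big)\,d\theta .
\end{equation}
\end{lemma}

\begin{proof}
Start with $C_0=0$. While $C_{i-1}\ne V$, choose $C_i\supsetneq C_{i-1}$ to maximize the slope
\[
\mu_i=\frac{\psi(C_i)-\psi(C_{i-1})}{\dim C_i-\dim C_{i-1}},
\]
which has only finitely many possible values. The slopes are non-negative. They are non-increasing, since if $\mu_{i+1}>\mu_i$ then $C_{i+1}$ would have been a better choice than $C_i$. Let $F_\theta$ be the last $C_i$ with $\mu_i>\theta$, or $0$ if there is none. Then~\eqref{eq:flag1} is a telescoping sum.

Each function $X\mapsto\dim(X\cap Z_i)$ is supermodular, so $\psi(X)+\psi(X')\le\psi(X+X')+\psi(X\cap X')$. With $X_i=X\cap C_i$, this gives
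\[
\psi(X_i)-\psi(X_{i-1})\le\psi(X_i+C_{i-1})-\psi(C_{i-1})\le\mu_i(\dim X_i-\dim X_{i-1}).
\]
Summing over the indices with $\mu_i\le\eta$ yields~\eqref{eq:flag2}.
\end{proof}

The remaining two lemmas show that feasibility never forces much dependence between threads.

\begin{lemma}\label{lem:rank}
Let $\Gamma$ be a matrix of rank at most $R$ over a field, and let $\mu$ be a distribution on the positions $(y,z)$ of its nonzero entries. There is a distribution on these positions that has the same two marginals as $\mu$ and has mutual information at most $\log R$.
\end{lemma}

\begin{proof}
Let $\mu_1,\mu_2$ be the marginals. Delete the rows and columns of probability zero, and put $N(y)=\{z:\Gamma(y,z)\ne0\}$. We must minimize $\E_{y\sim\mu_1}\KL(\nu_y\|\mu_2)$ over distributions $\nu_y$ on $N(y)$, subject to $\E_{y\sim\mu_1}\nu_y=\mu_2$. Introduce a multiplier $\log g(z)$ for each constraint. For fixed multipliers, the optimal $\nu_y$ is proportional to $\mu_2g$ on $N(y)$. The objective is convex and continuous on a compact convex set, so by the minimax theorem the minimum equals
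\[
\sup_{g>0}\ \E_{(y,z)\sim\mu}\log\frac{g(z)}{G(y)},\qquad\text{where }G(y)=\sum_{z'\in N(y)}\mu_2(z')g(z').
\]
By Jensen's inequality, it suffices to show that $\E_\mu[g(z)/G(y)]\le R$ for every $g>0$.

We use the random-order argument of Caro and Wei. Give each pair $(y,z)$ in the support of $\mu$ an independent exponential clock of rate $\mu(y,z)g(z)$. Call $(y,z)$ a \emph{leader} if it rings first among all pairs $(y',z')$ with $z'\in N(y)$. This has probability $\mu(y,z)g(z)/G(y)$. List the leaders $(y_1,z_1),(y_2,z_2),\dots$ in the order in which they ring. Then $\Gamma(y_i,z_i)\ne0$, and $\Gamma(y_i,z_{i'})=0$ for $i'<i$. These entries form a nonsingular triangular matrix, so there are at most $R$ leaders. Taking expectations finishes the proof.
\end{proof}

A \emph{chain cost} is a function
\[
\chi(B)=\sum_j\sum_{F\in\mathcal F_j}\omega_{j,F}\dim(\spn B_j\cap F),
\]
where each $\mathcal F_j$ is a chain of subspaces of $V_j$ and the coefficients are non-negative.

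\begin{lemma}\label{lem:recouple}
Let $T_1,\dots,T_r$ be disjoint random sets of atoms whose union $B$ is always feasible. Put $t_s=\E|T_s|>0$ and $b=\E|B|$, and let $\chi$ be a chain cost. There are disjoint random sets $T'_1,\dots,T'_r$ with feasible union $B'$ such that $\E\chi(B')\le\E\chi(B)$ and, for every $s$, the set $T'_s$ has the same law as $T_s$ and
\[
I(T'_s;T'_{-s})\le p\,t_s\log(eb/t_s).
\]
\end{lemma}

\begin{proof}
Call a joint law \emph{admissible} if it meets all the requirements except possibly the last inequality. The admissible laws form a nonempty compact set. Choose one of maximum entropy, fix $s$, and put $Y=T'_s$ and $Z=T'_{-s}$. The entropy equals $H(Y)+H(Z)-I(Y;Z)$. Hence $I(Y;Z)$ is the least mutual information of an admissible coupling of the laws of $Y$ and $Z$. We bound it by constructing other admissible couplings.

Let $(\mathbf Y,\mathbf Z)$ consist of $n$ independent copies of $(Y,Z)$. Place the vectors of the $i$th copy in the $i$th summand of $V_j^n$. We may assume $V_j\in\mathcal F_j$. The \emph{type} of an outcome $(\mathbf y,\mathbf z)$ is the list of all the numbers
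\[
k_j=|\mathbf y|_j,\qquad k'_j=|\mathbf z|_j,\qquad d_{j,F}=\dim(\spn{\mathbf y\cup\mathbf z}_j\cap F^n)\quad(F\in\mathcal F_j).
\]
There are $n^{O(1)}$ types, with the implied constant independent of $n$.

Condition on a type. For each $j$ we construct a subspace $G_j\subseteq V_j^n$ that is complementary to every span $X=\spn{\mathbf y\cup\mathbf z}_j$ of this type and satisfies
\begin{equation}\label{eq:G}
\dim(G_j\cap F^n)\ge\dim F^n-d_{j,F}\qquad(F\in\mathcal F_j).
\end{equation}
Start with $G_j=0$ and take the members $F$ of the chain in increasing order. While $\dim G_j<\dim F^n-d_{j,F}$, add to $G_j$ a vector of $F^n$ lying outside all the subspaces $G_j+(X\cap F^n)$. These are finitely many proper subspaces of $F^n$, and the field is infinite, so such a vector exists. Each step preserves $G_j\cap X=0$.

Now let $\mathbf y$ and $\mathbf z$ range separately over their conditional supports. Let $\Gamma(\mathbf y,\mathbf z)$ be the product, over $j$, of the determinant of their $k_j+k'_j$ vectors in the quotient $V_j^n/G_j$. It is nonzero on every outcome of the given type. Conversely, suppose $\Gamma(\mathbf y,\mathbf z)\ne0$. Then in each copy the threads are disjoint and have feasible union. Also $\spn{\mathbf y\cup\mathbf z}_j$ meets $G_j$ trivially, so by~\eqref{eq:G} it meets $F^n$ in dimension at most $d_{j,F}$. The total cost of the $n$ copies is therefore at most that of an outcome of the given type.

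The Laplace expansion writes the $j$th determinant as a sum of $\binom{k_j+k'_j}{k_j}$ terms, each a function of $\mathbf y$ times a function of $\mathbf z$. The function $f(k,k')=k\log(e(k+k')/k)$, with $f(0,k')=0$, is concave, non-decreasing in both arguments, and homogeneous of degree one. Hence
\[
\log\operatorname{rank}\Gamma\le\sum_jf(k_j,k'_j)\le f\Big(\sum_jk_j,\sum_jk'_j\Big)\le p\,f(|\mathbf y|,|\mathbf z|).
\]
Apply Lemma~\ref{lem:rank} within each type, and mix the resulting couplings. This gives a coupling $(\tilde{\mathbf Y},\tilde{\mathbf Z})$ of the laws of $\mathbf Y$ and $\mathbf Z$. Its mutual information exceeds the conditional mutual information given the type by at most the entropy of the type. By concavity of $f$,
\[
I(\tilde{\mathbf Y};\tilde{\mathbf Z})\le O(\log n)+np\,t_s\log(eb/t_s).
\]
The coordinates of $\tilde{\mathbf Y}$ are independent, so the left side is at least $\sum_iI(\tilde Y_i;\tilde Z_i)$ by (F3). The average of the $n$ couplings $(\tilde Y_i,\tilde Z_i)$ is admissible, and mutual information is convex when both marginals are fixed. Thus $I(Y;Z)\le p\,t_s\log(eb/t_s)+O((\log n)/n)$. Let $n\to\infty$.
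\end{proof}

\subsection{A good system for low slack}

Here one thread per class suffices. The difficulty is that a heavy thread may be revealed by the lighter atoms it displaces, and we can afford a leak of only a small multiple of $\log p$ per atom. We therefore keep the lighter classes out of those subspaces in which the heavier ones are concentrated.

\begin{proposition}\label{prop:low}
There is a good thread system of mass $W=c\sum_\ell w_\ell\,\E|M_\ell^0|$.
\end{proposition}

\begin{proof}
Let $N_1,\dots,N_L$ be independent, with $N_\ell$ distributed as $M_\ell^0$. Let the thread $T_\ell$ be the $c$-sample of $N_\ell$, with robustness parameter $\lambda_0$ and share $1$. Put $W_j=\sum_\ell w_\ell\,\E|T_\ell|_j$, so that $\sum_jW_j\le pW$.

For each $j$ we make the following definitions, omitting $j$ from the notation when it is fixed. Apply Lemma~\ref{lem:flag} to
\[
\psi(X)=\sum_iw_i\,\E\dim(X\cap\spn{T_i}),
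\]
for which $\psi(V_j)=W_j$. Put
\[
s_\ell=\sum_{i<\ell}2^{\ell-i}\,\E|T_i|_j,\qquad
\eta_\ell=\min\{\theta:\dim F_\theta\le s_\ell\},\qquad
R_\ell=F_{\eta_\ell},\qquad
X_\ell=R_\ell+\sum_{i<\ell}\spn{T_i}.
\]
Let $\Delta$ be the union of the sets $T_\ell\cap\rej_j(N_\ell,X_\ell)$ over all $\ell$ and $j$. What remains of $T_\ell$ is independent modulo the heavier threads, so $\bigcup_\ell T_\ell\setminus\Delta$ is feasible.

\emph{Discards.} The sampling of $T_\ell$ is independent of $(N_\ell,X_\ell)$, and $\E\dim X_\ell\le2s_\ell$. By~\eqref{eq:rej}, the space $V_j$ therefore causes at most $2cs_\ell$ discards from $T_\ell$ in expectation. Separation of the weights gives
\[
\sum_\ell w_\ell s_\ell\le W_j\sum_{d\ge1}(2/\log p)^d\le4W_j/\log p .
\]
Consequently
\begin{equation}\label{eq:lowdrop}
\sum_\ell w_\ell\,\E|T_\ell\cap\Delta|\le8cpW/\log p=8\varepsilon W .
\end{equation}

\emph{Leaks.} Let $X_\ell^{-i}$ be defined like $X_\ell$, but without the summand $\spn{T_i}$. Let $\Delta_i$ be the union of the sets $T_\ell\cap\rej_j(N_\ell,X_\ell^{-i})$ over all $\ell\ne i$ and all $j$. Then $\Delta_i\subseteq\Delta$, and $(T_{-i},\Delta_i)$ is independent of $T_i$. By~\eqref{eq:rej},
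\begin{equation}\label{eq:lowleak}
\iota_i\le\E|T_i\cap\Delta|+c\sum_j\sum_{\ell>i}\delta_j(i,\ell),\qquad
\delta_j(i,\ell)=\E\big[\dim(\spn{N_\ell}\cap X_\ell)-\dim(\spn{N_\ell}\cap X_\ell^{-i})\big].
\end{equation}

Fix $j$. Any three subspaces satisfy
\[
\dim(N\cap(X+Z))-\dim(N\cap X)=\dim(Z\cap(X+N))-\dim(Z\cap X),
\]
because both sides equal $\dim(X+Z)+\dim(X+N)-\dim(X+Z+N)-\dim X$. Take $X=X_\ell^{-i}$, $Z=\spn{T_i}$ and $N=\spn{N_\ell}$. Since $Z$ is independent of $(X,N)$, we may replace it on the right by a fresh copy $Z'_i$ without changing the expectation. As $R_\ell\subseteq X_\ell^{-i}\subseteq X_\ell$, we get
\[
\delta_j(i,\ell)\le\E\big[\dim(Z'_i\cap(X_\ell+\spn{N_\ell}))-\dim(Z'_i\cap R_\ell)\big].
\]
The right side is non-negative for every $i$, including $i\ge\ell$. Summing with weights $w_i$ and applying~\eqref{eq:flag2} gives
\begin{align*}
\sum_{i<\ell}w_i\delta_j(i,\ell)
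&\le\E\big[\psi(X_\ell+\spn{N_\ell})-\psi(R_\ell)\big]\\
&\le\int_0^{\eta_\ell}\E\big[\dim(\spn{N_\ell}\cap F_\theta)+\dim X_\ell-\dim R_\ell\big]\,d\theta\\
&\le\int_0^{\eta_\ell}\Big(\E\dim(\spn{N_\ell}\cap F_\theta)+\frac{s_\ell}2\Big)\,d\theta .
\end{align*}

We now sum over $\ell$ at a fixed $\theta$. The sets $M_\ell^0$ are disjoint parts of one feasible set, so their spans form a direct sum. Therefore $\sum_\ell\E\dim(\spn{N_\ell}\cap F_\theta)\le\dim F_\theta$. Next, $\theta<\eta_\ell$ implies $s_\ell<\dim F_\theta$. Since $s_{\ell+1}\ge2s_\ell$, the terms $s_\ell/2$ with $\eta_\ell>\theta$ also sum to at most $\dim F_\theta$. By~\eqref{eq:flag1}, we conclude that $\sum_\ell\sum_{i<\ell}w_i\delta_j(i,\ell)\le2W_j$.

Combining this with~\eqref{eq:lowdrop} and~\eqref{eq:lowleak}, and using $\log p\ge8$, we obtain
\[
\sum_iw_i\iota_i\le8\varepsilon W+2cpW\le3\varepsilon W\log p .
\]
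Finally, $\log\lambda_0-1\ge\frac18\log p$. So the left side of~\eqref{eq:good} is at most $8\varepsilon W+96\varepsilon W\le W/4$.
\end{proof}

\subsection{A good system for high slack}

For $k\ge1$, a robust sample of $M_\ell^k$ is too small by a factor of $4^k$. We take $4^k$ such samples and use Lemma~\ref{lem:recouple} to make them only weakly dependent. Leaks of order $p$ per atom are affordable here.

\begin{proposition}\label{prop:high}
There is a good thread system of mass $W=c\sum_\ell w_\ell\,\E|M_\ell^+|$.
\end{proposition}

\begin{proof}
Fix a class $\ell$. Take the $c$-sample $B$ of $M_\ell^+$, and send each sampled atom of $M_\ell^k$ to one of $4^k$ threads of \emph{level} $k$, uniformly and independently. Each of these threads is a $(c4^{-k})$-sample of $M_\ell^k$, so it is $\lambda_k$-robust. Give it the share $8^{-k}$. The shares in the class sum to at most $\sum_{k\ge1}2^{-k}=1$. Write $b_\ell=\E|B|$ and $b_{\ell,k}=c\,\E|M_\ell^k|$, and omit the levels with $b_{\ell,k}=0$.

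We recouple the threads class by class, starting with the heaviest, and let different classes be independent. Let $B_\ell$ be the union of the recoupled threads of class $\ell$, and let $B_{<\ell}=\bigcup_{i<\ell}B_i$. When we reach class $\ell$, the law of $B_{<\ell}$ is already fixed. For each $j$, apply Lemma~\ref{lem:flag} to $\psi_j(X)=\E\dim(X\cap\spn{B_{<\ell}}_j)$, obtaining subspaces $F_{j,\theta}$. Then apply Lemma~\ref{lem:recouple} to the threads of class $\ell$ with the chain cost
\[
\chi(N)=\sum_j\int_0^\infty\dim(\spn N_j\cap F_{j,\theta})\,d\theta .
\]
Recoupling preserves the law of each thread, and hence its robustness. By~\eqref{eq:sample} and~\eqref{eq:flag1},
\[
\E\chi(B_\ell)\le\E\chi(B)\le c\sum_j\psi_j(V_j)\le cp\sum_{i<\ell}b_i .
\]

\emph{Discards.} Let $\Delta$ consist of the atoms of $\bigcup_\ell B_\ell$ whose vector in some $V_j$ is spanned by earlier atoms of this union. The remaining atoms form a feasible set. By~\eqref{eq:rej}, the independence of the classes, and~\eqref{eq:flag2} with $\eta=\infty$,
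\[
\E|B_\ell\cap\Delta|\le\sum_j\E\,\psi_j(\spn{B_\ell}_j)\le\E\chi(B_\ell)\le cp\sum_{i<\ell}b_i .
\]
Separation of the weights then gives $\sum_\ell w_\ell\,\E|B_\ell\cap\Delta|\le2cpW/\log p=2\varepsilon W$.

\emph{Leaks.} Define $\Delta_s$ by the same rule as $\Delta$, after deleting $T_s$ from the union. It is a function of $T_{-s}$ and is contained in $\Delta$. In each $V_j$, the atoms spanned by their predecessors after the deletion were also spanned before it, and their number falls by at most $|T_s|_j$. Hence $|\Delta\setminus\Delta_s|\le p|T_s|$.

A thread of class $\ell$ and level $k$ has expected size $t=4^{-k}b_{\ell,k}$. By Lemma~\ref{lem:recouple}, its leak is at most $pt(2+\log(b_\ell/t))$. The leaks of all $4^k$ such threads sum to at most
\[
p\,b_{\ell,k}\big(2+k\log4+\log(b_\ell/b_{\ell,k})\big)\le p\big((2+2k)b_{\ell,k}+b_\ell\big).
\]
Also $\log(\lambda_k8^{-k})-1\ge K2^{k-1}p$. So the leak terms of class $\ell$ in~\eqref{eq:good} total at most
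\[
w_\ell\cdot\frac8K\sum_{k\ge1}2^{-k}\big((2+2k)b_{\ell,k}+b_\ell\big)\le\frac{24}K\,w_\ell b_\ell .
\]
The left side of~\eqref{eq:good} is thus at most $(2\varepsilon+24/K)W\le W/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separated}]
By Lemma~\ref{lem:threads}, the masses in Propositions~\ref{prop:low} and~\ref{prop:high} sum to at least $\frac23c\cdot\opt$. One of them is at least $c\cdot\opt/3$. Apply Proposition~\ref{prop:good} to that system.
\end{proof}

\section{Arbitrary Weights}\label{sec:general}

\begin{theorem}\label{thm:general}
For every linear $p$-matchoid and all independent non-negative weights, there is a monotone online algorithm whose expected reward against every adversary is at least
\[
\frac{c}{96\lceil\log_2\log p\rceil}\cdot\opt=\Omega\!\left(\frac{\log p}{p\log\log p}\right)\cdot\opt .
\]
In particular, this holds for every intersection of $p$ matroids representable over a common field.
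\end{theorem}

\begin{proof}
Let $d=\lceil\log_2\log p\rceil$. By monotone convergence, there is an integer $n$ such that replacing all weights outside $[2^{-n},2^n)$ by zero loses at most half of $\opt$. For $0\le r<d$, let $w^{(r)}(x)$ be the largest member of
\[
\{0\}\cup\{2^i:\ |i|\le n,\ i\equiv r\pmod d\}
\]
that does not exceed $w(x)$. Whenever $w(x)\in[2^{-n},2^n)$, we have $\sum_rw^{(r)}(x)\ge w(x)/2$. So for some $r$, the prophet's expected reward under $w^{(r)}$ is at least $\opt/(4d)$.

Distinct positive values of $w^{(r)}$ differ by a factor of at least $2^d\ge\log p$. Run the algorithm of Theorem~\ref{thm:separated} on these rounded weights. An adversary who sees the unrounded weights is a randomized adversary for the rounded instance. The rounding is monotone and never increases a weight, so the theorem follows.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

We give two examples. The first shows that Theorem~\ref{thm:separated} is tight up to a constant factor, and hence that Theorem~\ref{thm:general} is tight up to $O(\log\log p)$. The second shows why our method needs representability.

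The first example and its analysis are due to Fotakis, Platanos and Tolias~\cite{FPT}. We repeat them with the base $8$ replaced by an integer $g\ge\log p\ge8$, so that the weights are separated. Take disjoint sets $P_1,\dots,P_p$ of items, with $|P_\ell|=g^\ell$. Layer $\ell$ has one element for each tuple in $P_\ell\times\dots\times P_p$. This element has weight $g^{-\ell}$ with probability $1/\prod_{j>\ell}|P_j|$, and weight zero otherwise. A set is feasible if no two of its elements share an item, which is an intersection of $p$ partition matroids. The layers arrive in the order $p,p-1,\dots,1$.

Let $Y_\ell\in[0,1]$ be the gambler's reward from layer $\ell$, and let $Q_\ell=\sum_{j>\ell}Y_j$. Earning $Y_j$ uses at least a $Y_j$ fraction of $P_j$. Given the history before layer $\ell$, the expectation of $Y_\ell$ is therefore at most $\prod_{j>\ell}(1-Y_j)\le e^{-Q_\ell}$. Since $e^y\le1+(e-1)y$ on $[0,1]$, it follows that $\E e^{Q_{\ell-1}}\le\E e^{Q_\ell}+e-1$. By Jensen's inequality, the gambler's expected reward is at most $\log(1+(e-1)p)$.

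The prophet treats the layers in the order $1,\dots,p$. For each unused item of $P_\ell$ in turn, it takes a positive-weight element of layer $\ell$ that starts with this item and conflicts with no earlier choice, if there is one. At the start of layer $\ell$, at least $\frac67$ of $P_\ell$ is unused. At most $\frac87g^\ell$ elements have been chosen by the end of the layer, so at most a fraction $\frac87g^\ell\sum_{j>\ell}g^{-j}\le\frac8{49}$ of the tuples at any unused item are blocked. Each attempt thus succeeds with probability at least $1-e^{-41/49}>\frac12$. Hence $\opt\ge3p/7$, and the ratio is $\Omega(p/\log p)$.

For the second example, take disjoint two-element sets $Y_1,\dots,Y_n,Z_1,\dots,Z_n$. Any two of the sets $Y_i\cup Z_{i'}$ with $i\ne i'$ share at most two elements. They are therefore exactly the dependent four-element sets of a sparse paving matroid of rank four. Choose $i$ uniformly and consider the threads $(Y_i,Z_i)$. The only feasible coupling of their laws is the original one, and its mutual information is $\log n$. So Lemma~\ref{lem:recouple} is false for general matroids, even when $p=1$. This is an obstacle to our proof, not a lower bound on the ratio, and we do not know whether a sublinear ratio is possible for arbitrary matroids.

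We also do not know whether the factor $\log\log p$ in Theorem~\ref{thm:general} is necessary. It enters only in Section~\ref{sec:general}, where we create gaps of $\log p$ between the weight classes. The gaps are needed because each heavy atom may displace about $cp=\Theta(\log p)$ lighter ones.

\end{document}
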